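\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Recovering a Model of PA]{Recovering an Arithmetically Saturated Model\\
of Peano Arithmetic from\\ Its Automorphism Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\pa}{{\sf PA}}
\DeclareMathOperator{\scl}{Scl}
\DeclareMathOperator{\ssy}{SSy}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\begin{abstract}
We give a short proof of Schmerl's theorem that the automorphism group of a
countable, arithmetically saturated model of Peano Arithmetic determines the
Turing degree of the jump of its theory. The proof shows more: the group
determines the model.
\end{abstract}

\maketitle

How much of a countable, recursively saturated model $\MM$ of Peano Arithmetic
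can be read off from the abstract group $\aut(\MM)$? The problem goes back to
Kaye, Kossak and Kotlarski \cite{kkk}. Most of what is known concerns
arithmetically saturated models, for which Lascar \cite{la} proved the small
index property. The first invariant to be recovered was the standard system.

\bigskip

{\sc Theorem 1}: (Kossak--Schmerl \cite{ks}) {\em Countable, arithmetically
saturated models of $\pa$ with isomorphic automorphism groups have the same
standard system.}

\bigskip

The theory proved harder to recover. Nurkhaidarov \cite{n} found four
completions of \pa\ that the groups tell apart. Schmerl then obtained continuum
many, by means of the following result.

\bigskip

{\sc Theorem 2}: (Schmerl \cite[Theorem~4]{sch}) {\em Let $\MM$ and $\NN$ be
countable, arithmetically saturated models of $\pa$ with isomorphic automorphism
groups. Then $\Th(\MM)' \equiv_T \Th(\NN)'$.}

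\bigskip

The proof in \cite{sch}, which is the only one we know of, shows that a long
list of properties of elementary submodels, ending with recursive saturation,
can be recognized in the group. It draws on Kaye's description of the closed
normal subgroups, the results of \cite{ns} on stabilizers and interstices, the
theory of lofty models and the $\omega$-property, and the construction of models
with prescribed substructure lattices.

The proof given here needs none of these. Like the earlier one, it begins by
using Lascar's Theorem to make the group isomorphism continuous. After that it
uses only saturation and two elementary facts available in \pa, K\"onig's Lemma
and the finite Ramsey Theorem. It also reaches a stronger conclusion.

\bigskip

{\sc Theorem 3}: {\em Let $\MM$ and $\NN$ be countable, arithmetically saturated
models of $\pa$, and let $\alpha : \aut(\MM) \to \aut(\NN)$ be an isomorphism of
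groups. Then there is an isomorphism $\sigma : \MM \to \NN$ such that
$\alpha(g) = \sigma g \sigma^{-1}$ for all $g \in \aut(\MM)$.}

\bigskip

In particular $\Th(\MM) = \Th(\NN)$ and $\ssy(\MM) = \ssy(\NN)$, so Theorems~1
and~2 follow at once. Theorem~3 also answers, in the negative, the
arithmetically saturated case of \cite[Question~7]{sch}.

Our plan is the one familiar from the reconstruction of $\aleph_0$-categorical
structures \cite{az}: each orbit in $\MM$ is a quotient of an orbit in $\NN$,
and we pull definable relations back along the quotient maps. The obstacle is
that in a model of \pa\ an invariant relation need not be definable. We get
around it by showing that a parameter-free formula, restricted to a product of
orbits, can be expressed in terms of {\em finitely many} orbits using only
$\wedge$ and $\exists$. The same goes for its negation. Both pullbacks are then
type-definable, so they are separated by a formula.

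Notation and standard facts are in \S1. The lemmas about a single model,
including the one just described, are in \S2. Definability is transferred from
one model to the other in \S3, and in \S4 we obtain $\sigma$ by counting.

\bigskip

{\bf \S1.\@ Preliminaries.} All models are models of \pa, and our general
reference is \cite{ksbook}. Formulas have no parameters other than those
displayed. {\em Definable} means definable with parameters, and {\em
$0$-definable} means definable without them. The Skolem closure of $a$ is
$\scl(a)$. We write $\bar a \equiv \bar b$ if $\tp(\bar a) = \tp(\bar b)$, and
$\bar a \equiv_\Delta \bar b$ if the two tuples satisfy the same formulas from
the set $\Delta$. A set or function is {\em $\MM$-finite} if it is bounded and
definable in $\MM$. We identify it with its code, and $|u| \in M$ denotes the
size of $u$ as computed in $\MM$. An {\em orbit} is an orbit of $\aut(\MM)$ on
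some $M^n$.

A countable, arithmetically saturated model $\MM$ has the following basic
properties.

\begin{itemize}
\item[(S1)] $\ssy(\MM)$ contains the type of each tuple from $M$, and it
contains every set that is arithmetical in finitely many of its members.
\item[(S2)] If $\Sigma(\bar x,\bar y) \in \ssy(\MM)$ is a set of formulas and
$\Sigma(\bar x,\bar a)$ is finitely satisfiable in $\MM$, then
$\Sigma(\bar x,\bar a)$ is realized in $\MM$.
\item[(S3)] $\bar a \equiv \bar b$ iff $\bar a$ and $\bar b$ lie in the same
orbit.
\end{itemize}

\noindent The words ``by saturation'' refer to (S1) and (S2). The one deeper
result that we quote is the small index property \cite{la}.

\bigskip

{\sc Lascar's Theorem}: {\em If $\MM$ is countable and arithmetically saturated,
then each subgroup of countable index in $\aut(\MM)$ contains the stabilizer of
some element of $M$.}

\bigskip

For the rest of the paper, $\MM$ and $\NN$ are countable and arithmetically
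saturated. Call $R \subseteq M^n$ {\em closed} if it is the set of realizations
of some set of formulas $\Sigma(\bar x) \in \ssy(\MM)$.

\bigskip

{\sc Lemma 1.1}: {\em Orbits are closed, and so is any relation defined from
closed relations using $\wedge$ and $\exists$. Any two disjoint closed subsets
of $M^n$ are separated by a $0$-definable set.}

\bigskip

{\it Proof}. Orbits are closed by (S1) and (S3), and the case of $\wedge$ is
clear. By saturation, $\exists y \bigwedge \Sigma(\bar x,y)$ is equivalent to
the set of formulas $\exists y \bigwedge \Sigma_0(\bar x,y)$ with
$\Sigma_0 \subseteq \Sigma$ finite, and this set is recursive in $\Sigma$.
Finally, if $\Sigma$ and $\Sigma'$ have no common realization, then, by
saturation, neither do $\Sigma_0$ and $\Sigma'$ for some finite
$\Sigma_0 \subseteq \Sigma$. Then $\bigwedge \Sigma_0$ defines a separating
set. \qed

\bigskip

{\bf \S2.\@ Defining Relations from Orbits.} This section takes place in $\MM$.
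The first lemma is the usual coheir argument (see \cite{lp}). It will play the
part that independence relations play in Rosendal's proofs that automorphism
groups are boundedly generated \cite{ro}.

\bigskip

{\sc Lemma 2.1}: {\em For all $a,c \in M$ there is $d \in M$ such that
$(a,d) \equiv (a,c)$ and, whenever $(a,c') \equiv (a,c)$, there is $d' \in M$
with $(c,d') \equiv (c',d') \equiv (c,d)$.}

\bigskip

{\it Proof}. Let $\Sigma(x)$ consist of the type of $c$ over $a$ together with
all formulas $\psi(a,c,x)$ that are satisfied by every element of $\scl(a)$.
This set is arithmetical in $\tp(a,c)$, and it is finitely satisfiable because
$\scl(a) \prec \MM$. Let $d$ realize it.

Suppose that $(a,c') \equiv (a,c)$. If $\psi(c,d)$ holds, then
$\neg\psi(c,x) \notin \Sigma$. So $\psi(c,s)$ holds for some $s \in \scl(a)$,
and hence so does $\psi(c',s)$. Thus
$\{\psi(c,x) \wedge \psi(c',x) : \psi \in \tp(c,d)\}$ is finitely satisfiable.
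By saturation, some $d'$ realizes it. \qed

\bigskip

For $\MM$-finite functions $f_1, \ldots, f_n$, we write
$\dom(\bar f) = \bigcap_k \dom(f_k)$ and $\bar f(i) = (f_1(i), \ldots, f_n(i))$.
The next lemma gives functions whose joint values at certain points have
prescribed properties, although those points look alike to each function taken
by itself. The padding device in its proof is borrowed from a well known proof
of the induced Ramsey theorem for bipartite graphs (see \cite[\S9.3]{di}).

\bigskip

{\sc Lemma 2.2}: {\em Let $P_1, \ldots, P_n \subseteq M$ be orbits, where
$n \geq 2$. Let $\theta_0(\bar x), \ldots, \theta_m(\bar x)$ be formulas, each
satisfied by some tuple in $P_1 \times \cdots \times P_n$, and let $\Delta$ be a
finite set of binary formulas. Then there are $\MM$-finite functions
$f_1, \ldots, f_n$ and $e_0, \ldots, e_m \in M$ such that
\begin{itemize}
\item[(1)] $\dom(\bar f) = \{e_0, \ldots, e_m\}$;
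\item[(2)] $\MM \models \theta_j(\bar f(e_j))$ for all $j$;
\item[(3)] $(f_k,e_j) \equiv_\Delta (f_k,e_0)$ for all $j$ and $k$.
\end{itemize}}

\bigskip

{\it Proof}. Let $r = 2^{|\Delta|}$, and let $\tau : M^2 \to [0,r)$ be a
definable function that records which formulas of $\Delta$ a pair satisfies.
Call a function $\chi$ from an initial segment of $M$ into $[0,r)$ {\em good} if
there are $y_{jk} \in \dom(\chi)$, for $j \leq m$ and $1 \leq k \leq n$, such
that
\begin{equation}
\MM \models \theta_j(y_{j1}, \ldots, y_{jn}) \quad\mbox{and}\quad
\chi(y_{jk}) = \chi(y_{0k}) \quad \mbox{for all } j,k. \tag{$*$}
\end{equation}
A $0$-definable $\chi : M \to [0,r)$ is constant on each $P_k$, so it is good.

It follows that there is $c \in M$ such that every $\MM$-finite
$\chi : [0,c) \to [0,r)$ is good. For otherwise the $\MM$-finite $\chi$ that are
not good would form a $0$-definable $r$-branching tree with nodes of every
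length. The leftmost path through those nodes that have arbitrarily long
extensions in the tree would be a $0$-definable $\chi : M \to [0,r)$ that is not
good.

The rest of the argument is carried out inside $\MM$. Let $\ell = mr^c+1$ and
$L = \ell c$. For each $L$-element set $B = \{b_0 < \cdots < b_{L-1}\}$, define
$f_B : B \to [0,c)$ by
$$f_B(b_{tc+y}) = y \qquad (t < \ell,\ y < c).$$
Color $B$ with the sequence $\langle \tau(f_B,b_s) : s < L \rangle$. There are
at most $r^L$ colors, so the finite Ramsey Theorem gives a homogeneous set $H$
of size $(m+2)(nL+1)$. Thus there are functions $\chi_t : [0,c) \to [0,r)$, for
$t < \ell$, such that
$$\tau(f_B,b_{tc+y}) = \chi_t(y) \quad
\mbox{for every $L$-element } B \subseteq H.$$
By the choice of $\ell$, there are $t_0 < \cdots < t_m$ for which the
$\chi_{t_j}$ are all the same function $\chi$. By the choice of $c$, there are
$y_{jk} < c$ satisfying $(*)$ for this $\chi$.

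Pick $e_0 < \cdots < e_m$ in $H$ so that each of the $m+2$ intervals into which
they divide the rest of $H$ has at least $nL$ points. In each interval reserve
$L$ points for each $k$, no point being reserved twice. For fixed $k$, the
numbers $t_jc + y_{jk}$ are less than $L$ and strictly increase with $j$. So, by
adding points reserved for $k$, we can enlarge $\{e_0, \ldots, e_m\}$ to an
$L$-element set $B_k \subseteq H$ in which each $e_j$ has position
$t_jc + y_{jk}$.

Let $f_k = f_{B_k}$. Then (1) holds because $n \geq 2$. Also,
$f_k(e_j) = y_{jk}$ and $\tau(f_k,e_j) = \chi(y_{jk})$, so (2) and (3) follow
from $(*)$. \qed

\bigskip

Saturation turns this into the lemma on which the paper rests.

\bigskip

{\sc Lemma 2.3}: {\em Let $P_1, \ldots, P_n \subseteq M$ be orbits, where
$n \geq 2$, and let $\varphi(\bar x)$ be a formula for which
$R = \{\bar x \in P_1 \times \cdots \times P_n : \MM \models \varphi(\bar x)\}$
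is nonempty. Then there are orbits $O \subseteq M^n$ and
$O_1, \ldots, O_n \subseteq M^3$ such that
\begin{equation}
\bar x \in R \iff \exists \bar z\, \exists w\,
\Big[\, \bar z \in O \wedge \bigwedge_{k=1}^n (z_k,w,x_k) \in O_k \Big].
\tag{$**$}
\end{equation}}

\bigskip

{\it Proof}. Let $p_k$ be the type of the elements of $P_k$, and let $\Theta$ be
the set of formulas $\theta(\bar x)$ satisfied by at least one tuple in $R$. By
saturation, $\theta \in \Theta$ iff
$\{\theta,\varphi\} \cup \bigcup_k p_k(x_k)$ is finitely satisfiable. So
$\Theta$ is arithmetical in $p_1, \ldots, p_n$, and the following conditions on
$f_1, \ldots, f_n, e$ are expressed by a set of formulas in $\ssy(\MM)$.

\begin{itemize}
\item[(a)] The $f_k$ are $\MM$-finite functions, $e \in \dom(\bar f)$, and each
$f_k(e)$ realizes $p_k$.
\item[(b)] $\varphi(\bar f(i))$ holds for every $i \in \dom(\bar f)$.
\item[(c)] For each $\theta \in \Theta$ and each finite $\Delta$, there is
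$i \in \dom(\bar f)$ such that $\theta(\bar f(i))$ holds and
$(f_k,i) \equiv_\Delta (f_k,e)$ for all $k$.
\end{itemize}

\noindent Consider finitely many of these formulas. Let $\theta_0$ be the
conjunction of the members of $\bigcup_k p_k(x_k)$ that they involve, let
$\theta_1, \ldots, \theta_m$ be the members of $\Theta$ that they involve, and
let $\Delta$ be the union of the finite sets that they involve. Lemma~2.2,
applied to the formulas $\theta_j \wedge \varphi$, shows that they can be
satisfied with $e = e_0$. Hence, by saturation, some $\bar f, e$ satisfy all of
(a)--(c).

Let $O$ be the orbit of $\bar f$, and let $O_k$ be the orbit of
$(f_k,e,f_k(e))$. If $\bar z, w$ witness the right side of $(**)$, then
$x_k \in P_k$, $w \in \dom(\bar z)$ and $\bar x = \bar z(w)$ by~(a). Since
$\bar z \equiv \bar f$, (b) gives $\varphi(\bar x)$. So $\bar x \in R$.

Conversely, let $\bar x \in R$. Then $\tp(\bar x) \subseteq \Theta$. By (c) and
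saturation, there is $i \in \dom(\bar f)$ such that $\bar f(i) \equiv \bar x$
and $(f_k,i) \equiv (f_k,e)$ for all $k$. Thus $\bar f, i$ witness the right
side of $(**)$ for the tuple $\bar f(i)$. An automorphism taking $\bar f(i)$ to
$\bar x$ takes them to witnesses for $\bar x$. \qed

\bigskip

{\bf \S3.\@ Transferring Definability.} Fix an isomorphism
$\alpha : \aut(\MM) \to \aut(\NN)$, and let $G = \aut(\MM)$ act on $N$ through
$\alpha$. Now one group is the full automorphism group of both models, so
everything below remains true with $\MM$ and $\NN$ interchanged. The stabilizer
$G_a$ of a point $a$ of either model has countable index. By Lascar's Theorem,
it contains the stabilizer of a point of the other model.

A {\em cover} of an orbit $P \subseteq M$ is a map $\rho$ from an orbit
$Q \subseteq N$ onto $P$ such that $\rho(gy) = g\rho(y)$ for all $g \in G$ and
$y \in Q$. Every orbit $Ga \subseteq M$ has a cover: choose $b \in N$ with
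$G_b \leq G_a$, and let $\rho(gb) = ga$.

\bigskip

{\sc Lemma 3.1}: {\em If $\rho : Q \to P$ is a cover, then its kernel
$K = \{(y,y') \in Q^2 : \rho(y) = \rho(y')\}$ is closed in $\NN$.}

\bigskip

{\it Proof}. Let $b \in Q$ and $a = \rho(b)$. Choose $c \in M$ with
$G_c \leq G_b$, and define $\lambda : Gc \to Q$ by $\lambda(gc) = gb$. Take $d$
as in Lemma~2.1, and let $O \subseteq Q^2$ be the orbit of $(b,\lambda(d))$. By
Lemma~1.1, it is enough to show that
$$(y,y') \in K \iff \exists z\, [\, (y,z) \in O \wedge (y',z) \in O \,].$$
Since $d = gc$ for some $g \in G_a$, we have $\rho(\lambda(d)) = a$. Hence
$O \subseteq K$, which gives the implication from right to left.

For the other implication we may assume, by invariance, that $y = b$. Then
$y' = hb$ for some $h \in G_a$. Lemma~2.1, with $c' = hc$, gives $d'$ such that
$(c,d')$ and $(hc,d')$ are both in the orbit of $(c,d)$. Applying $\lambda$, we
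see that $z = \lambda(d')$ works. \qed

\bigskip

{\sc Lemma 3.2}: {\em Let $\rho_k : Q_k \to P_k$ be covers, for
$1 \leq k \leq n$, and let $D \subseteq M^n$ be definable. Then there is a
definable $D^* \subseteq N^n$ such that, for all
$\bar y \in Q_1 \times \cdots \times Q_n$,
$$\bar y \in D^* \iff (\rho_1(y_1), \ldots, \rho_n(y_n)) \in D.$$
If $D$ is $0$-definable, then $D^*$ can be taken to be $0$-definable.}

\bigskip

{\it Proof}. First, for any $n$ and any covers, the preimage of an orbit
$O \subseteq P_1 \times \cdots \times P_n$ is closed. Indeed, fix $\bar b$ in
the preimage. A tuple $\bar y \in Q_1 \times \cdots \times Q_n$ is in the
preimage iff there is $\bar y'$ in the orbit of $\bar b$ with
$\rho_k(y_k) = \rho_k(y'_k)$ for all $k$. This condition is closed by
Lemmas~3.1 and~1.1.

Next, let $D$ be $0$-definable, and let
$R = D \cap (P_1 \times \cdots \times P_n)$. We claim that the preimage of $R$
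is closed. This is trivial if $R$ is empty or $n = 1$. Otherwise, express $R$ as
in $(**)$. Each of the variables $z_1, \ldots, z_n, w$ there is confined to a
single orbit in $M$; choose a cover of each of these orbits. As covers are onto,
the same expression defines the preimage of $R$ from the preimages of
$O, O_1, \ldots, O_n$. The claim follows by Lemma~1.1. It applies equally to the
complement of $D$. So we have two closed sets that partition
$Q_1 \times \cdots \times Q_n$, and Lemma~1.1 gives a $0$-definable $D^*$
separating them.

Finally, let $D$ be defined by $\varphi(a,\bar x)$. Choose a cover $\rho_0$ of
the orbit of $a$, and apply the $0$-definable case to $\varphi(x_0,\bar x)$ and
$\rho_0, \ldots, \rho_n$. In the resulting formula, substitute for $y_0$ any $b$
with $\rho_0(b) = a$. \qed

\bigskip

As a first consequence, we get a new proof of the theorem of Nurkhaidarov and
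Schmerl \cite[Coro.~3.14]{ns} that the two models have the same point
stabilizers.

\bigskip

{\sc Corollary 3.3}: {\em For each $a \in M$ there is $b \in N$ with
$G_b = G_a$.}

\bigskip

{\it Proof}. Let $\rho : Q \to Ga$ be a cover, and let $\rho(y) = a$. Lemma~3.2,
applied to equality, gives a $0$-definable $E \subseteq N^2$ whose restriction
to $Q$ is the kernel of $\rho$. No three elements of $Q$ violate the axioms for
an equivalence relation. So, by saturation, $E$ is an equivalence relation on
some $0$-definable $X \supseteq Q$. Let $b$ be the least element of the class of
$y$ in $X$. Then $gb = b$ iff $(gy,y) \in E$ iff $ga = a$. \qed

\bigskip

{\bf \S4.\@ The Proof of Theorem 3.} We keep the notation of \S3. Call an
element of either model {\em large} if it exceeds every $0$-definable element.
By saturation, there are large $a_0 \in M$ and $b_1 \in N$. By Corollary~3.3,
there are $b_0 \in N$ and $a_1 \in M$ with $G_{b_0} = G_{a_0}$ and
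$G_{a_1} = G_{b_1}$. The codes $a = \langle a_0,a_1 \rangle$ and
$b = \langle b_0,b_1 \rangle$ are then both large, and $G_a = G_b$.

Let $P = Ga$ and $Q = Gb$, and define the bijection $\pi : P \to Q$ by
$\pi(ga) = gb$. A {\em trace} is the intersection of $P^n$, or of $Q^n$, with a
definable relation of the corresponding model. Both $\pi$ and $\pi^{-1}$ are
covers, so Lemma~3.2 shows that
\begin{equation}
R \subseteq P^n \mbox{ is a trace} \iff
\pi[R] \subseteq Q^n \mbox{ is a trace.} \tag{$\dagger$}
\end{equation}
Notice that a trace is definable if it is contained in a definable subset of
$P^n$ or $Q^n$.

We will define $\sigma$ by comparing the size of a set with the size of its
image. Two lemmas make this possible.

\bigskip

{\sc Lemma 4.1}: {\em For each $s \in M$, there is an $\MM$-finite
$u \subseteq P$ with $|u| = s$. The same holds for $\NN$ and $Q$.}

\bigskip

{\it Proof}. Since $a$ is large, each formula in $\tp(a)$ defines an unbounded
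set, and that set has an $\MM$-finite subset of size $s$. By saturation, some
$\MM$-finite $u$ of size $s$ is contained in all of these sets. By (S3),
$u \subseteq P$. \qed

\bigskip

{\sc Lemma 4.2}: {\em A set $u \subseteq P$ is $\MM$-finite iff $\pi[u]$ is
$\NN$-finite.}

\bigskip

{\it Proof}. By symmetry, one direction suffices. Let $u$ be $\MM$-finite and
nonempty, and let $v = \pi[u]$. By $(\dagger)$, $v = D \cap Q$ for some
definable $D \subseteq N$. Also by $(\dagger)$, the relation $\pi(x) < \pi(x')$
is a linear order of $u$ that is definable in $\MM$. In this order, each
nonempty definable subset of $u$ has a first and a last element, and the
successor relation is definable. Returning to $\NN$ by $(\dagger)$, we find
that:

\begin{itemize}
\item[(1)] each nonempty trace contained in $v$ has a minimum and a maximum;
\item[(2)] the set $S$ of pairs $y < y'$ of consecutive elements of $v$ is a
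trace.
\end{itemize}

\noindent There are no $(y,y') \in S$ and $z \in D \cap Q$ with $y < z < y'$. By
(2) and saturation, there is a $0$-definable $X \supseteq Q$ such that there are
no $(y,y') \in S$ and $z \in D \cap X$ with $y < z < y'$. We claim that
$$v = D \cap X \cap [\min v, \max v],$$
which proves the lemma. Clearly $v$ is contained in the right side. Let $z$
belong to the right side, and use (1) to get the greatest $y \in v$ with
$y \leq z$. If $y < z$, then (1) also gives a least $y' \in v$ above $z$. But
then $(y,y') \in S$, contrary to the choice of $X$. So $z = y \in v$. \qed

\bigskip

The last step is in the spirit of Visser's theorem \cite{vi} that
bi-interpretable extensions of \pa\ coincide, although we do not need that
theorem. Let $u,u' \subseteq P$ be $\MM$-finite. By $(\dagger)$ and Lemma~4.2,
there is a definable injection $u \to u'$ in $\MM$ iff there is a definable
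injection $\pi[u] \to \pi[u']$ in $\NN$. That is, $|u| \leq |u'|$ iff
$|\pi[u]| \leq |\pi[u']|$. Together with Lemmas~4.1 and~4.2, this shows that
$$\sigma(|u|) = |\pi[u]|$$
defines an order-preserving bijection $\sigma : M \to N$.

Let $s,s' \in M$. An $\MM$-finite subset of $P$ of size $s+s'$ splits into
$\MM$-finite pieces of sizes $s$ and $s'$. Applying $\pi$ gives
$\sigma(s+s') = \sigma(s) + \sigma(s')$. If $u,u',u'' \subseteq P$ have sizes
$s$, $s'$ and $ss'$, then there is a definable bijection $u \times u' \to u''$.
By $(\dagger)$, $\pi$ carries it to a definable bijection
$\pi[u] \times \pi[u'] \to \pi[u'']$. So $\sigma(ss') = \sigma(s)\sigma(s')$.
Therefore $\sigma$ is an isomorphism from $\MM$ onto $\NN$.

Finally, if $g \in G$ and $u \subseteq P$ is $\MM$-finite, then
$$\sigma(g(|u|)) = |\pi[g[u]]| = |\alpha(g)[\pi[u]]| = \alpha(g)(\sigma(|u|)).$$
Hence $\alpha(g) = \sigma g \sigma^{-1}$. This proves Theorem~3, and with it
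Theorem~2. \qed

\bigskip

{\it Remark}: Arithmetic saturation, as opposed to recursive saturation, was
needed for Lascar's Theorem, for the set $\Sigma$ in Lemma~2.1, and for the set
$\Theta$ in Lemma~2.3. We make no claim about \cite[Question~7]{sch} for models
that are only recursively saturated.

\end{document}
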